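\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref}
\usepackage[parfill]{parskip}
\numberwithin{equation}{section}
\newcommand{\MLS}{\mathrm{MLS}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}

\title[Magnetic MLS rigidity without area or flux]{Marked length spectrum rigidity for magnetic surfaces at high energy and near constant curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that on a closed oriented surface there is an open set of Anosov magnetic systems, containing all Anosov metrics and all Anosov systems of constant curvature and constant intensity, on which the marked length spectrum alone determines the system among \emph{all} Anosov magnetic systems. The only exceptions are the known families of constant curvature and constant intensity. On this set, this removes both the area and the cohomology hypotheses from the theorem of Assenza, De Simoi, Marshall Reber, and Terek. In particular, rigidity holds for every magnetic field over an Anosov metric once the energy is high enough.
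\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a closed, connected, oriented surface of genus at least two. A \emph{magnetic system} $(g,b)$ consists of a smooth Riemannian metric and a smooth function on $M$. Its \emph{magnetic geodesics} are the unit speed curves $\gamma$ with geodesic curvature $b\circ\gamma$, and the system is \emph{Anosov} if the resulting flow on the unit tangent bundle is Anosov. In that case each non-trivial free homotopy class contains exactly one closed magnetic geodesic, and the lengths of these curves form the \emph{marked length spectrum} $\MLS(g,b)$. We call two systems \emph{isometric} if a diffeomorphism isotopic to the identity pulls one back to the other.

For $b=0$, the marked length spectrum determines the metric. This is due to Otal \cite{Otal} and Croke \cite{Croke} in negative curvature, and to Guillarmou, Lefeuvre, and Paternain \cite{GLP} for Anosov metrics. After work of Grognet \cite{Grognet}, Marshall Reber \cite{MR}, and Echevarr\'ia Cuesta \cite{EC}, it was proved by Assenza, De Simoi, Marshall Reber, and Terek \cite[Theorem 1.1]{ADMT} that two Anosov magnetic systems with the same marked length spectrum are isometric, provided that
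\begin{equation}\label{eq:extra}
\mathrm{Area}(g_1)=\mathrm{Area}(g_2)\quad\text{and}\quad [b_1\Omega_{g_1}]=[b_2\Omega_{g_2}],
\end{equation}
where $\Omega_g$ is the area form. Beaufort, Mu\~noz-Thon, and Richardson \cite{BMR} have since studied exact systems with the action in place of the length.

The hypotheses \eqref{eq:extra} cannot simply be deleted. Call $(g,b)$ \emph{homogeneous} if $b$ and the Gaussian curvature $K$ are both constant. Homogeneous systems come in one-parameter families with a common marked length spectrum; see \cite{Pat}, \cite[Section 4]{ADMT}, and Section~\ref{sec:ex}. We know of no other examples. We therefore say that an Anosov system $(g_1,b_1)$ is \emph{rigid} if, for every Anosov system $(g_2,b_2)$ with $\MLS(g_1,b_1)=\MLS(g_2,b_2)$, the two systems are either isometric or both homogeneous.

\begin{conj}\label{conj}
Every Anosov magnetic system on $M$ is rigid.
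\end{conj}

Dairbekov and Paternain \cite[Theorem A]{DP} showed that an Anosov magnetic flow is contact only if $b=0$ or the system is homogeneous. Combined with \cite{GLP}, this shows that these two kinds of systems are rigid. That argument is lost under an arbitrarily small perturbation. Our main result is that the conclusion survives. Neighborhoods are taken in the $C^\infty$ topology.

\begin{thm}\label{thm:main}
There is an open set $\mathcal U$ of Anosov magnetic systems on $M$ such that
\begin{enumerate}
\item $\mathcal U$ contains $(g,0)$ for every Anosov metric $g$;
\item $\mathcal U$ contains every homogeneous Anosov system;
\item every system in $\mathcal U$ is rigid.
\end{enumerate}
\end{thm}

Only one of the two systems being compared has to lie in $\mathcal U$. The other is an arbitrary Anosov system, with no condition on its area, its cohomology class, its curvature, or its distance from the first.

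A particle of speed $s$ in the field $b$ traces out the magnetic geodesics of $(g,b/s)$. Thus Theorem~\ref{thm:main} gives rigidity at high energy.

\begin{cor}\label{cor}
Let $g$ be an Anosov metric and let $b\in C^\infty(M)$. There is $s_0$ such that $(g,b/s)$ is Anosov and rigid for all $s\ge s_0$. If $K$ and $b$ are not both constant, then every Anosov system with the marked length spectrum of $(g,b/s)$ is isometric to it.
\end{cor}

The first step in the proof applies to all Anosov systems. Put $a=2\pi|\chi(M)|$ and
\[
A=\frac{\mathrm{Area}(g)}{a},\qquad \Phi=\frac1a\int_Mb\,\Omega_g,\qquad t(g,b)=\frac{\Phi}{\sqrt{A-\Phi^2}}.
\]
We will see that $A>\Phi^2$ for Anosov systems. We call $t(g,b)$ the \emph{normalized flux}. The hypotheses \eqref{eq:extra} force the normalized fluxes to be equal, and it is enough that they be close.

\begin{thm}\label{thm:gap}
For every Anosov magnetic system there are a neighborhood $\mathcal V$ and $\delta>0$ with the following property. Suppose $(g_1,b_1)\in\mathcal V$, and $(g_2,b_2)$ is any Anosov system with
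\[
\MLS(g_1,b_1)=\MLS(g_2,b_2)\quad\text{and}\quad |t(g_1,b_1)-t(g_2,b_2)|<\delta .
\]
Then the two systems are isometric, or both are homogeneous.
\end{thm}

The proofs go as follows. By \cite{EC}, we may assume that the metrics are conformal. We deform the first system by the $SU(\infty)$ Toda equation, with the normalized flux as time. This equation is classical in the study of self-dual and Einstein--Weyl geometry \cite{BF,Ward}, and Lemma~\ref{lem:toda} is a form of its Lax pair. The deformation preserves the orbits but not their lengths. The argument of Katok \cite{Katok}, as adapted in \cite{ADMT,BMR}, shows that the deformation passes through the second system if it exists for long enough. Equality of the lengths then becomes an overdetermined boundary value problem for a wave equation, and we derive an integral identity for its solutions. This proves Theorem~\ref{thm:gap}.

Near a homogeneous system the deformation exists for all time, and a second identity gives a coercive estimate which is uniform in the flux of the second system. Near a non-hyperbolic Anosov metric we show instead that the flux of the second system must be small. For this we prove a quantitative form of \cite[Theorem A]{DP} and an isoperimetric inequality in the space of orbits.

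We do not prove Conjecture~\ref{conj}. The identity \eqref{eq:first} contains a weight $1+z$ which we cannot control for two general systems whose normalized fluxes are far apart.

\section{Preliminaries}

We identify all unit tangent bundles with the bundle of directions $\pi:SM\to M$. A metric $g$ determines the geodesic, horizontal, and vertical vector fields $X,H,V$. Their dual forms $\alpha,\beta,\psi$ satisfy
\[
d\alpha=\psi\wedge\beta,\qquad d\beta=-\psi\wedge\alpha,\qquad d\psi=-K\alpha\wedge\beta .
\]
The magnetic flow is generated by $F=X+bV$ and preserves $\mu=\alpha\wedge\beta\wedge\psi$. We write $\av{\cdot}$ for the average over $SM$ with respect to $\mu$, and set
\[
\omega=\iota_F\mu=-d\alpha+b\,\alpha\wedge\beta,\qquad \K=K-Hb+b^2 .
\]
Then $[F,V]=-H$ and $[F,H]=\K V-bF$. We use the following known facts about Anosov magnetic systems.

\begin{enumerate}
\item[(F1)] The weak unstable and stable bundles are spanned by $F$ and $Y^\pm=H+r^\pm V$, where $r^-<r^+$ are $C^1$ functions and
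\begin{equation}\label{eq:ric}
Fr^\pm+(r^\pm)^2+\K=0,\qquad [F,Y^\pm]=-r^\pm Y^\pm-bF.
\end{equation}
See \cite{HK} and \cite[Section 2.3]{EC}. The functions $r^\pm$ depend continuously on the system in the $C^1$ topology. This follows from the $C^1$ section theorem \cite[Section 3]{HPS}, whose bunching hypothesis holds for volume-preserving Anosov flows in dimension three. Since the weak leaves are transverse to the compact fibers, each of them is a covering space of $M$.
\item[(F2)] The flow is orbit equivalent to a hyperbolic geodesic flow by a homeomorphism isotopic to the identity \cite{Ghys}. In particular, it is transitive.
\item[(F3)] If $f\in C^\infty(M)$, $\theta$ is a smooth $1$-form on $M$, and $f(x)+\theta_x(v)$ integrates to zero over every closed orbit, then $f=0$ and $\theta$ is exact \cite[Theorem B]{DP}.
\item[(F4)] If two systems have the same marked length spectrum, their flows are conjugate by a smooth diffeomorphism isotopic to the identity; see \cite[Theorem 1.1]{GRH} and \cite[Section 1]{ADMT}. After pulling back one system by a diffeomorphism of $M$ isotopic to the identity, the two metrics are conformal \cite[Theorem 1.1]{EC}.
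\end{enumerate}

Averaging the Riccati equation and applying the Gauss--Bonnet theorem gives
\begin{equation}\label{eq:GB}
\av{(r^\pm)^2}+\av{(b-\Phi/A)^2}=\frac{A-\Phi^2}{A^2}.
\end{equation}
Hence $A>\Phi^2$. The homothety $(g,b)\mapsto(c^2g,b/c)$ multiplies $\omega$, $\Phi$, $A$, $F$ by $c$, $c$, $c^2$, $c^{-1}$, respectively, and it fixes $t(g,b)$. We call a system \emph{normalized} if $A-\Phi^2=1$. For such a system,
\[
\Phi=t,\qquad A=1+t^2 .
\]

Let $g_0$ be the hyperbolic metric conformal to $g$; it depends continuously on $g$. Write $b\Omega_g=\Phi\Omega_{g_0}+d\theta$ and set
\begin{equation}\label{eq:tau}
\tau=\alpha-\Phi\psi_0-\pi^*\theta .
\end{equation}
Then $d\tau=-\omega$. Since $\psi_0-\psi$ is pulled back from $M$, we have $\int_{SM}\tau\wedge\omega=2\pi a(A-\Phi^2)$. This number does not depend on the choice of primitive.

We say that two normalized Anosov systems form an \emph{isospectral pair} if their metrics are conformal and there is a diffeomorphism $h$ of $SM$, isotopic to the identity, with
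\begin{equation}\label{eq:pair}
h^*\omega_2=\omega_1,\qquad h_*(A_1F_1)=A_2F_2 .
\end{equation}
We write $t_1,t_2$ for their normalized fluxes. The next lemma restates \cite[Lemmas 2.1 and 2.2]{ADMT}.

\begin{lem}\label{lem:pair}
Two Anosov systems with the same marked length spectrum become an isospectral pair after pulling back the second by a diffeomorphism isotopic to the identity and normalizing both. If the resulting systems are equal, the original ones are isometric.
\end{lem}

\begin{proof}
Let $h$ be the conjugacy from (F4). By transitivity, $h^*\mu_2=(A_2/A_1)\mu_1$, so $h^*\omega_2=(A_2/A_1)\omega_1$. Comparing the integrals of $\tau_i\wedge\omega_i$, we find that the factors $c_i=(A_i-\Phi_i^2)^{-1/2}$ satisfy $c_1A_1=c_2A_2$. This gives \eqref{eq:pair} after rescaling. Finally, homothetic systems with the same marked length spectrum are equal.
\end{proof}

We also need the conformal argument of \cite[Theorem 3.1]{ADMT} for a map which need not preserve time.

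\begin{lem}\label{lem:katok}
Let $(g_1,b_1)$ and $(g_2,b_2)$ be normalized Anosov systems with the same normalized flux and with $g_2=e^{2f}g_1$. If $\phi^*\omega_2=\omega_1$ for a diffeomorphism $\phi$ of $SM$ isotopic to the identity, then the two systems are equal.
\end{lem}

\begin{proof}
The map $\phi$ sends oriented orbits to oriented orbits, and $\phi^*\tau_2-\tau_1$ is closed. Since $\pi^*:H^1(M,\R)\to H^1(SM,\R)$ is an isomorphism, we can add a closed form to $\theta_2$ to make $\phi^*\tau_2-\tau_1$ exact.

Let $\Gamma_1$ be a closed orbit of $F_1$, and put $\gamma=\pi(\Gamma_1)$ and $\Gamma_2=\phi(\Gamma_1)$. Choose a homotopy from $\Gamma_2$ to $\Gamma_1$, project it to $M$, and lift it to the weak stable leaf of $\Gamma_2$ for $F_2$. The lift ends at a closed curve $\Gamma'$ over $\gamma$. As $\omega_2$ vanishes on the leaf,
\[
\int_{\Gamma'}\tau_2=\int_{\Gamma_2}\tau_2=\int_{\Gamma_1}\tau_1 .
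\]
The two homotopies have the same projection and $d\psi_0=\pi^*\Omega_{g_0}$, so $\int_{\Gamma'}\psi_0=\int_{\Gamma_1}\psi_0$. Also, $\int_{\Gamma'}\alpha_2$ is at most the $g_2$-length of $\gamma$. It follows that
\[
u(x,v)=e^{f(x)}-1+(\theta_1-\theta_2)_x(v)
\]
has non-negative integral over every closed orbit of $F_1$. By \cite{LT}, $u$ is cohomologous to a continuous non-negative function. Since the areas agree, $\av u=\av{e^f}-1\le\av{e^{2f}}^{1/2}-1=0$. So that function vanishes, and (F3) shows that $f=0$ and $d\theta_1=d\theta_2$.
\end{proof}

\section{Proof of Theorem~\ref{thm:gap}}\label{sec:gap}

Fix a normalized Anosov system $(g_1,b_1)$ and write $g_1=\rho_1g_0$. From now on, $\Delta=\dv\nabla$, $\nabla$, and Sobolev norms refer to $g_0$, and $\int_M$ denotes the \emph{average} with respect to $\Omega_{g_0}$. Dots denote derivatives in $t$, and $A=A(t)=1+t^2$. Consider the Toda equation
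\begin{equation}\label{eq:toda}
\ddot\rho=\Delta\log\rho+2,\qquad \rho(t_1)=\rho_1,\quad\dot\rho(t_1)=2b_1\rho_1 .
\end{equation}
This is a quasilinear wave equation. It has a unique smooth positive solution near $t_1$, which depends continuously on the data and on $g_0$. The solution continues as long as $(\log\rho,\dot\rho)$ stays bounded in $H^5\times H^4$ \cite[Chapter 16]{Taylor}. Set
\[
g(t)=\rho g_0,\qquad b(t)=\frac{\dot\rho}{2\rho}.
\]
Averaging \eqref{eq:toda} gives $\int_M\rho=A(t)$. Hence $(g(t),b(t))$ is normalized and has normalized flux $t$.

\begin{lem}\label{lem:toda}
Let $\phi_t$ be the isotopy of $SM$ generated by $-H(t)$, with $\phi_{t_1}=\mathrm{Id}$. Then $\phi_t^*\omega(t)=\omega_1$, and $(g(t),b(t))$ is Anosov. Moreover, suppose that $Q$ solves
\begin{equation}\label{eq:Q}
\partial_t(\rho\dot Q)=\Delta Q .
\end{equation}
If $\Gamma$ is a closed orbit of $F_1$, then the integral of $\dot Q+HQ$ over the closed orbit $\phi_t(\Gamma)$ of $F(t)$ does not depend on $t$.
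\end{lem}

\begin{proof}
We have $\dot\alpha=b\alpha$, and \eqref{eq:toda} says that $\partial_t(b\Omega_g)=-K\Omega_g$. Since $\iota_H\omega=\psi-b\alpha$,
\[
\mathcal L_H\omega=-K\alpha\wedge\beta-d(b\alpha)=\dot\omega .
\]
Thus $\phi_t^*\omega(t)$ is constant. So $F(t)$ is smoothly conjugate to a time change of $F_1$, and is Anosov.

Let $i$ be the rotation by $\pi/2$, which does not depend on $t$, and put $\eta=\dot Q\alpha+\pi^*(dQ\circ i)$. Then $\eta(F)=\dot Q+HQ$ and $d(dQ\circ i)=-\rho^{-1}(\Delta Q)\Omega_g$. Therefore
\[
\dot\eta(F)=\ddot Q+b\dot Q+H\dot Q,\qquad d\eta(H,F)=H\dot Q-b\dot Q+\rho^{-1}\Delta Q .
\]
These agree by \eqref{eq:Q}. Hence $\frac{d}{dt}\int_{\phi_t(\Gamma)}\eta=\int_{\phi_t(\Gamma)}(\dot\eta-\iota_Hd\eta)=0$.
\end{proof}

Now suppose that $(g_1,b_1)$ and $(g_2,b_2)$ form an isospectral pair. If $t_1=t_2$, they are equal by Lemma~\ref{lem:katok}. Reversing the orientation of $M$ changes the signs of $b$ and $t$ without changing the magnetic geodesics, so we may assume that $t_1<t_2$. Write $\iint=\int_{t_1}^{t_2}\int_M$ and set
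\[
m=\rho/A,\qquad n=\dot m,\qquad\text{so that}\qquad\int_Mm=1,\quad\int_Mn=0.
\]

\begin{prop}\label{prop:wave}
Suppose that the solution of \eqref{eq:toda} exists on $[t_1,t_2]$. Let $k$ solve
\begin{equation}\label{eq:k}
\partial_t(\rho\dot k)-\Delta k=-n,\qquad k(t_2)=\dot k(t_2)=0,
\end{equation}
and put $z=A\dot k$. Then $\dot k(t_1)=0$, and $k(t_1)$ is the constant $\kappa=-\iint nk$. Moreover,
\begin{equation}\label{eq:first}
\iint (1+z)\frac{An^2}{m}=4\iint nk .
\end{equation}
If $n\equiv0$, then both systems are homogeneous.
\end{prop}

\begin{proof}
Lemma~\ref{lem:katok}, applied to $h\circ\phi_{t_2}^{-1}$, gives $(g_2,b_2)=(g(t_2),b(t_2))$. The function $Q=k+\arctan t$ solves \eqref{eq:Q}, and $\dot Q+HQ=1/A_2$ at time $t_2$. By \eqref{eq:pair}, homotopic closed orbits of the two systems have lengths related by $\ell_1/A_1=\ell_2/A_2$. So Lemma~\ref{lem:toda} shows that, at time $t_1$, the function $\dot Q-1/A_1+dQ(iv)$ integrates to zero over every closed orbit of $F_1$. By (F3), $\dot Q(t_1)=1/A_1$ and $Q(t_1)$ is harmonic. Thus $\dot k(t_1)=0$ and $k(t_1)$ is a constant $\kappa$.

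Equation \eqref{eq:k} can be written as
\begin{equation}\label{eq:k2}
\Delta k=\partial_t(mz)+n=m\dot z+n(1+z).
\end{equation}
Averaging gives $\int_Mmz=0$, that is, $\int_Mm\dot k=0$. Hence
\[
\iint nk=-\iint(m-1)\dot k=\iint\dot k=-\kappa .
\]

Next, \eqref{eq:toda} reads $\partial_t^2(Am)=\Delta\log m+2$. Differentiating in $t$,
\[
A\ddot n+6t\dot n+6n=\Delta(n/m).
\]
Multiply by $Ak$ and integrate by parts. There are no boundary terms, because $k$ and $\dot k$ are constant on each boundary slice while $n$ and $\dot n$ have average zero. The left side becomes
\[
\iint n\left[\partial_t^2(A^2k)-6\partial_t(tAk)+6Ak\right]=\iint n(A\dot z+4k).
\]
By \eqref{eq:k2}, the right side becomes $\iint An\dot z+(1+z)An^2/m$. This proves \eqref{eq:first}.

If $n\equiv0$, then $2(m-1)=\Delta\log m$. The maximum principle gives $m\equiv1$, so $\rho=A$ and $b=t/A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
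By Lemma~\ref{lem:pair} and the reductions above, it suffices to consider an isospectral pair with $0<t_2-t_1<\delta$. For $\mathcal V$ and $\delta$ small, the solution of \eqref{eq:toda} exists on $[t_1,t_2]$. The functions $\log\rho$ and $k$ then satisfy uniform bounds in $C^2$. In particular, $|z|\le C\delta\le1/2$. The energy inequality for \eqref{eq:k} gives
\[
\|\dot k(t)\|_{L^2}\le C\int_{t_1}^{t_2}\|n\|_{L^2},\qquad \|k(t)\|_{L^2}\le C\delta\int_{t_1}^{t_2}\|n\|_{L^2}.
\]
Substituting into \eqref{eq:first}, we get $\iint n^2\le C\delta^2\iint n^2$, with $C$ independent of $\delta$. For $\delta$ small this forces $n\equiv0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

It suffices to find a neighborhood of rigid systems around each homogeneous Anosov system, and around $(g,0)$ for each Anosov metric $g$ of non-constant curvature. The union of the interiors of these neighborhoods is the required set $\mathcal U$.

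\subsection{Near a homogeneous system}

We keep the notation of Section~\ref{sec:gap}. A normalized homogeneous system corresponds to the solution $m\equiv1$. In the next two lemmas, constants may depend on a bound $T$ for $|t_1|$ and, locally uniformly, on $g_0$. They do \emph{not} depend on $t_2$.

\begin{lem}\label{lem:global}
Let $\epsilon>0$ and $|t_1|\le T$. If $(m-1,n)$ is small enough in $H^5\times H^4$ at time $t_1$, then the solution of \eqref{eq:toda} exists on $[t_1,\infty)$. Furthermore, for every $t_2>t_1$, the solution of \eqref{eq:k} satisfies
\begin{equation}\label{eq:small}
|m-1|+\sqrt A\,|n|+|z|\le\epsilon\qquad\text{on }M\times[t_1,t_2].
\end{equation}
\end{lem}

\begin{proof}
Put $t=\sinh s$, $w=m-1$, and $\nu=3\tanh s$. Then $\sqrt A\,n=w_s$, and \eqref{eq:toda} becomes the damped wave equation
\[
w_{ss}+\nu w_s+2w=\dv(m^{-1}\nabla w).
\]
The function $W=(1-\Delta)^2w$ satisfies
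\[
W_{ss}+\nu W_s+2W=\dv(m^{-1}\nabla W)+e,
\]
where $e$ is the commutator of $(1-\Delta)^2$ with $\dv((m^{-1}-1)\nabla\,\cdot\,)$, applied to $w$. Each term of $e$ is a product of a derivative of $m^{-1}-1$ and a derivative of $w$, each of order at most five, with total order at most six. Since $H^5\subset C^3$, we have $\|e\|_{L^2}\le C\|w\|_{H^5}^2$ as long as $\|w\|_{H^5}$ is small. The energy
\[
E=\int_MW_s^2+WW_s+2W^2+m^{-1}|\nabla W|^2
\]
is comparable to $\|w\|_{H^5}^2+\|w_s\|_{H^4}^2$, and
\[
E_s=-\int_M\left[(2\nu-1)W_s^2+\nu WW_s+2W^2+m^{-1}|\nabla W|^2\right]+O(E^{3/2}).
\]
For $s\ge1$ we have $\nu\in[2,3]$, so the integrand is uniformly positive definite. While $E$ is small, we therefore have $E_s\le CE$ for all $s$, and $E_s\le-cE$ for $s\ge1$, with $c>0$. By continuation, the solution is global, and $E(s)\le CE(s_1)e^{-c(s-s_1)}$, where $t_1=\sinh s_1$. This bounds the first two terms in \eqref{eq:small}.

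For the third, put $u=k\cosh s$. By \eqref{eq:k2},
\[
u_s=z+u\tanh s,\qquad z_s=m^{-1}\bigl(\Delta u-w_s(1+z)\bigr).
\]
Set $Z=(1-\Delta)z$, $U=(1-\Delta)u$, and $G=\int_MmZ^2+|\nabla U|^2$. Since $\|\Delta u\|_{H^1}\le C\|\nabla U\|_{L^2}$ and $H^2$ is an algebra,
\[
\|Z_s-m^{-1}\Delta U\|_{L^2}\le C\sqrt E\,(1+\sqrt G).
\]
Consequently,
\[
G_s\ge2\tanh s\int_M|\nabla U|^2-C\sqrt E\,(G+\sqrt G).
\]
The first term on the right is non-negative for $s\ge0$, and it is at least $-2G$ on the bounded interval where $s<0$. Since $G=0$ at $t=t_2$, Gr\"onwall's inequality, run backwards in time, gives
\[
\|z\|_{L^\infty}\le C\sqrt G\le C\int_{s_1}^\infty\sqrt E\,ds\le C\sqrt{E(s_1)}.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:coercive}
There is $\epsilon>0$, depending only on $T$, such that in the setting of Proposition~\ref{prop:wave}, the bounds $|t_1|\le T$ and \eqref{eq:small} imply $n\equiv0$.
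\end{lem}

\begin{proof}
Multiply \eqref{eq:k} in turn by $k$, $Ak$, and $tA\dot k$, and integrate. Both $\dot k$ and $\nabla k$ vanish at $t_1$ and $t_2$. Using $A\dot\rho=2t\rho+A^2n$, we obtain
\begin{align*}
\iint nk&=\iint\rho\dot k^2-|\nabla k|^2,\\
\iint Ank&=\iint A\rho\dot k^2+2t\rho k\dot k-A|\nabla k|^2,\\
2\iint tAn\dot k&=\iint A\rho\dot k^2+(1+3t^2)|\nabla k|^2-tnz^2 .
\end{align*}
Let $N=n-2m(k+t\dot k)$. Expanding the square and using the last two identities,
\[
\iint\frac{AN^2}{m}=\iint\frac{An^2}{m}+(4t^2-6A)\rho\dot k^2+(2-2t^2)|\nabla k|^2+4\rho k^2+2tnz^2 .
\]
We eliminate $\iint An^2/m$ using \eqref{eq:first} and the first identity. Since $A\rho\dot k^2=mz^2$, this gives
\[
\iint\frac{AN^2}{m}+2A|\nabla k|^2+2m(z^2-2Ak^2)=\iint2tnz^2-\frac{Azn^2}{m}.
\]
Now put $j=Ak$, so that $j_t^2=z^2+2tA\,\partial_t(k^2)+4t^2k^2$. One more integration by parts yields
\[
\iint m(z^2-2Ak^2)=2t_1A_1\kappa^2+\iint mj_t^2+2tAnk^2 .
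\]
Altogether,
\begin{equation}\label{eq:second}
\iint\frac{AN^2}{m}+2mj_t^2+2A|\nabla k|^2
=-4t_1A_1\kappa^2+\iint2tnz^2-\frac{Azn^2}{m}-4tAnk^2 .
\end{equation}

Let $\mathcal E=\iint AN^2+j_t^2$. For $\epsilon\le1/2$, the left side of \eqref{eq:second} is at least $\frac23\mathcal E$. Apply Hardy's inequality to $j-j(t_1)$, and note that $(t-t_1)^2\le A_1A(t)$ and $\int_\R dt/A=\pi$. We get
\[
\iint Ak^2=\iint\frac{j^2}{A}\le8A_1\mathcal E+2\pi A_1^2\kappa^2 .
\]
On the other hand, $\kappa=-\iint nk$, so $\kappa^2\le\pi\epsilon^2\iint Ak^2$ by \eqref{eq:small}. For $\epsilon$ small, we conclude that
\[
\iint Ak^2\le C\mathcal E,\qquad\kappa^2\le C\epsilon^2\mathcal E .
\]
Since $z=j_t-2tk$ and $n=N+2m(k+tz/A)$, we also have $\iint z^2+An^2\le C\mathcal E$. Finally, $|tn|\le\epsilon$ and $|z|\le\epsilon$. So the right side of \eqref{eq:second} is at most $C\epsilon\mathcal E$. For $\epsilon$ small, $\mathcal E=0$ and hence $n\equiv0$.
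\end{proof}

Now let $(g_1,b_1)$ be close to a given homogeneous Anosov system, and let $(g_2,b_2)$ have the same marked length spectrum. Pass to an isospectral pair. If $t_1=t_2$, the original systems are isometric. Otherwise, Lemmas~\ref{lem:global} and~\ref{lem:coercive} and Proposition~\ref{prop:wave}, applied with the orientation for which $t_1<t_2$, show that both are homogeneous. Thus $(g_1,b_1)$ is rigid.

\subsection{Near an Anosov metric}

Here we do not solve \eqref{eq:toda} globally. We bound $t_2$ using two invariants of the flow.

Consider a normalized Anosov system, and put $R^\pm=Ar^\pm$ and $B=Ab-t$. Then \eqref{eq:GB} reads
\begin{equation}\label{eq:GB2}
\av{(R^\pm)^2}+\av{B^2}=1 .
\end{equation}
By \eqref{eq:ric}, $F\log(r^+-r^-)=-(r^++r^-)$. So the positive Lyapunov exponent of the Liouville measure for the vector field $AF$ is
\[
\Lambda=\av{R^+}=\tfrac12\av{R^+-R^-}.
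\]
This is the first invariant.

For the second, let $\lambda$ be the continuous, flow-invariant $1$-form which satisfies $\lambda(F)=1$ and vanishes on the strong stable and unstable bundles. Its differential has been used to detect the contact property; see \cite{Ham,FH}. Define
\[
\mathcal I=-\frac{1}{2\pi a}\int_{SM}\frac{\lambda}{A}\wedge\frac{d\alpha}{A}=\frac{\av{\lambda(X)}}{A}.
\]
Both $\Lambda$ and $\mathcal I$ depend continuously on the system, and $\mathcal I=1$ when $b=0$.

\begin{lem}\label{lem:I}
The two members of an isospectral pair have the same $\Lambda$ and the same $\mathcal I$. Moreover, for every normalized Anosov system, the functions $p^\pm=\lambda(Y^\pm)$ satisfy
\begin{equation}\label{eq:I}
A(\mathcal I-1)=\av{(p^\pm+tR^\pm)^2}+t^2\av{B^2}.
\end{equation}
\end{lem}

\begin{proof}
The claim about $\Lambda$ follows from \eqref{eq:pair}. The same equation gives $h^*(\lambda_2/A_2)=\lambda_1/A_1$, and it shows that the smooth form $\zeta=h^*(\alpha_2/A_2)-\alpha_1/A_1$ vanishes on $F_1$. By invariance of $\lambda_1$, we have $\iota_{F_1}d\lambda_1=0$ in the sense of distributions. Thus the top-degree form $d\lambda_1\wedge\zeta$ is annihilated by $\iota_{F_1}$, so it is zero. Hence $\int\lambda_1\wedge d\zeta=0$, which says that $\mathcal I_1=\mathcal I_2$.

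For the identity, drop the superscripts and put $y=-\lambda(V)$. Invariance of $\lambda$ gives $F(\lambda(Y))=\lambda([F,Y])$ for every $C^1$ vector field $Y$. Therefore $Fy=\lambda(H)$, and
\begin{equation}\label{eq:p}
p=Fy-ry,\qquad Fp+rp=-b .
\end{equation}
It follows that $\av{by}=\av{p(Fy-ry)}=\av{p^2}$ and $\av{Rp}=-A\av b=-t$. As $\lambda(X)=1+by$, we get $A(\mathcal I-1)=\av{p^2}-t^2$. Expanding the right side of \eqref{eq:I} and using \eqref{eq:GB2} gives the same value.
\end{proof}

\begin{lem}\label{lem:dich}
Let $t\ne0$, and define $\epsilon\ge0$ by $t^2\epsilon^2=A(\mathcal I-1)$. Then
\[
\bigl\langle\,\bigl||R^\pm|-1\bigr|\,\bigr\rangle\le(2+|t|^{-1})\,\epsilon .
\]
\end{lem}

\begin{proof}
Put $q=-p/t$. By \eqref{eq:I}, we have $\av{|q-R|}\le\epsilon$ and $\av{|B|}\le\epsilon$. By \eqref{eq:p}, $AFq+Rq=1+B/t$. Let $\varphi$ be continuous, with $|\varphi(x)|\le(1+|x|)^{-1}$. Since $\av{\varphi(q)Fq}=0$,
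\[
\av{\varphi(q)(q^2-1)}=t^{-1}\av{\varphi(q)B}+\av{q\varphi(q)(q-R)}\le(1+|t|^{-1})\,\epsilon .
\]
Letting $\varphi(x)$ tend pointwise to $\operatorname{sign}(x^2-1)/(1+|x|)$, we get $\av{||q|-1|}\le(1+|t|^{-1})\epsilon$. The triangle inequality finishes the proof.
\end{proof}

To deduce that $\Lambda$ is close to $1$, we must rule out that $R^+$ and $R^-$ are close to each other on a large set. We do this with a rough isoperimetric inequality for spacelike curves in the space of orbits. In constant curvature this space is the de Sitter plane (see \cite{Xiao} for inequalities of this type in de Sitter space). An estimate on fibers plays a similar role in \cite{Croke}.

\begin{lem}\label{lem:iso}
For every isospectral pair,
\[
\bigl\langle(R_2^+-R_2^-)^{-1/2}\bigr\rangle\le C,
\]
where the average is taken for the second system, and $C$ depends only on $(g_1,b_1)$ and is locally uniform in it.
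\end{lem}

\begin{proof}
Fix a hyperbolic structure on $M$, with universal cover $\mathbb H^2$ and circle at infinity $S^1$. Let $\mathcal O$ be the space of orbits of $F_1$ lifted to $S\mathbb H^2$. By (F2), the endpoints $(x^-,x^+)$ of an orbit identify $\mathcal O$ equivariantly with $S^1\times S^1$ minus the diagonal, and the weak leaves are the level sets of $x^\pm$. By (F1), each factor has a $\pi_1(M)$-invariant $C^1$ structure for which this identification is a $C^1$ diffeomorphism. The form $\omega_1$ induces an area element $D(x^-,x^+)\,|dx^-dx^+|$ on $\mathcal O$, with $D$ continuous and positive. Define the length of a $C^1$ curve $\mathcal C\subset\mathcal O$ by
\[
L(\mathcal C)=\int_{\mathcal C}\sqrt{D\,|dx^-dx^+|}.
\]

Let $\mathcal C$ be the image in $\mathcal O$ of a fiber $S_x\mathbb H^2$ under the lift of $h^{-1}$. The map $h$ preserves $\omega$ and the weak foliations, so we may compute $L(\mathcal C)$ in the second system. There, $V=(Y^+-Y^-)/(r^+-r^-)$ and $|\omega(Y^+,Y^-)|=r^+-r^-$. Hence
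\[
L(\mathcal C)=\sqrt{A_2}\int_{S_x\mathbb H^2}(R_2^+-R_2^-)^{-1/2}\,\psi .
\]
Since $A_2=1+t_2^2$, it suffices to prove that
\begin{equation}\label{eq:iso}
L(\mathcal C)\le C(1+|t_2-t_1|).
\end{equation}

\emph{Step 1: choice of a center.} Each lifted weak leaf meets each fiber exactly once. So $\mathcal C$ is the graph $x^+=f(x^-)$ of a circle homeomorphism without fixed points. We regard the points of $\mathcal C$ as oriented geodesics of $\mathbb H^2$.

Two of these geodesics cross at a right angle. Indeed, use the upper half-plane model, with one of them running from $0$ to $\infty$. As $x$ increases from $0$, the point $f(x)$ increases from $-\infty$, until either $x$ reaches $\infty$ or $f(x)$ reaches $0$. At some moment before this, $x+f(x)=0$, as required.

Let $o$ be the crossing point. Parametrize $S^1$ by the visual angle at $o$, and lift $f$ so that $x<f(x)<x+2\pi$. Put $c=\pi/16$. We claim that either $f(x)-x\le2\pi-2c$ for all $x$, or $f(x)-x\ge2c$ for all $x$. If not, there are $y\le x<y+2\pi$ with $f(y)>y+2\pi-2c$ and $f(x)<x+2c$. Monotonicity gives $x>y+2\pi-4c$. Modulo $2\pi$, both $f([y,x])$ and $(x,y+2\pi)$ then lie in the arc $(y-4c,y+2c)$. So every geodesic in $\mathcal C$ has an endpoint in this arc, whose length is less than $\pi/2$. This is impossible for two geodesics which are perpendicular at $o$. The claim follows, and after reflecting the circle we may assume that $f(x)-x\le2\pi-2c$ for all $x$.

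\emph{Step 2: an area bound.} Let
\[
\mathcal R=\{f(x^-)\le x^+\le x^-+2\pi-c\}\subset\mathcal O,
\]
and let $\mathcal C_o\subset\mathcal O$ be the image of the fiber over $o$, that is, the set of $F_1$-orbits through $o$. By \eqref{eq:tau}, the integral of $\tau_i$ over a fiber is $-2\pi t_i$. The closed form $h^*\tau_2-\tau_1$ integrates to zero over fibers, because they are trivial in $H_1(SM,\R)$. By Stokes' theorem, the signed area between $\mathcal C$ and $\mathcal C_o$ is therefore $\pm2\pi(t_2-t_1)$. The area between $\mathcal C_o$ and the curve $x^+=x^-+2\pi-c$ is a locally bounded, $\pi_1(M)$-invariant function of $o$, so it is bounded. Thus
\[
\mathrm{Area}(\mathcal R)\le2\pi|t_2-t_1|+C .
\]

\emph{Step 3: comparison of length and area.} For distinct points $x^-,x^+,\xi\in S^1$, put
\[
J^-=\int_{[x^+,\xi]}D(x^-,u)\,|du|,\qquad J^+=\int_{[\xi,x^-]}D(u,x^+)\,|du|,
\]
where each arc is the one avoiding the third point. The ratio $J^-J^+/D(x^-,x^+)$ does not depend on the $C^1$ charts. It is a positive, continuous, $\pi_1(M)$-invariant function on the space of distinct triples, where $\pi_1(M)$ acts cocompactly. Hence it is bounded below by some $c_0>0$.

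For $(x^-,x^+)\in\mathcal C$, take $\xi=x^++c$. By Step 1, both segments $\{x^-\}\times[x^+,\xi]$ and $[\xi-2\pi,x^-]\times\{x^+\}$ lie in $\mathcal R$. Fubini's theorem gives $\int_{\mathcal C}J^\pm|dx^\pm|\le\mathrm{Area}(\mathcal R)$. By the Cauchy--Schwarz inequality,
\[
L(\mathcal C)\le c_0^{-1/2}\int_{\mathcal C}\sqrt{J^-|dx^-|\;J^+|dx^+|}\le c_0^{-1/2}\,\mathrm{Area}(\mathcal R).
\]
This proves \eqref{eq:iso}.

It remains to check uniformity. Use the fiber over a base point as the $C^1$ model for both factors. By (F1), the holonomies of the weak foliations vary continuously in $C^1$ with $(g_1,b_1)$, so $D$ varies continuously on compact sets. By structural stability, the identifications of this fiber with $S^1$ vary continuously in $C^0$. The constants in Steps 2 and 3 are computed on compact fundamental sets, so they are locally uniform.
\end{proof}

\begin{prop}\label{prop:flux}
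Let $g$ be an Anosov metric of non-constant curvature, and let $\delta>0$. There is a neighborhood of $(g,0)$ such that every Anosov system sharing its marked length spectrum with a member of this neighborhood has normalized flux in $(-\delta,\delta)$.
\end{prop}

\begin{proof}
We may assume that $(g,0)$ is normalized. If the claim fails, there is a sequence of isospectral pairs in which the first system tends to $(g,0)$ and $|t_2|\ge\delta$. By Lemma~\ref{lem:I} and continuity, $\mathcal I_2=\mathcal I_1\to1$ and $\Lambda_2=\Lambda_1\to\Lambda(g,0)$. By \eqref{eq:GB2}, we have $\Lambda(g,0)\le1$. Equality would make $r^+$ constant, and then $K$ would be constant by \eqref{eq:ric}. So $\Lambda(g,0)<1$.

Since $A_2/t_2^2\le1+\delta^{-2}$, Lemma~\ref{lem:dich} gives $\av{||R_2^\pm|-1|}\to0$. Put $S=R_2^+-R_2^->0$ and fix $0<\eta<1$. Outside a set whose probability tends to zero, either $S\le\eta$ or $S\ge2-\eta$. By Lemma~\ref{lem:iso}, the set $\{S\le\eta\}$ has probability at most $C\sqrt\eta$. Therefore
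\[
2\Lambda(g,0)=\lim\av S\ge(2-\eta)(1-C\sqrt\eta).
\]
Letting $\eta\to0$ gives $\Lambda(g,0)\ge1$, a contradiction.
\end{proof}

To finish, let $g$ be an Anosov metric of non-constant curvature, and let $\mathcal V$ and $\delta$ be given by Theorem~\ref{thm:gap} at $(g,0)$. By Proposition~\ref{prop:flux}, we may shrink $\mathcal V$ so that $|t_1|,|t_2|<\delta/2$ whenever a system in $\mathcal V$ shares its marked length spectrum with another Anosov system. Theorem~\ref{thm:gap} then shows that every system in $\mathcal V$ is rigid. This completes the proof of Theorem~\ref{thm:main}. Corollary~\ref{cor} follows because $(g,b/s)\to(g,0)$ as $s\to\infty$. \qed

\section{Examples}\label{sec:ex}

We first describe the exceptional case. If $(g,b)$ is homogeneous and Anosov, then rescaling \cite[Lemma 4.1]{ADMT} gives
\[
\MLS(g,b)=(-K-b^2)^{-1/2}\,\MLS(g_0,0).
\]
Together with (F4), this shows that two homogeneous Anosov systems have the same marked length spectrum exactly when they define the same point of Teichm\"uller space and have the same value of $K+b^2$. So the exception in the definition of rigidity is necessary, and Theorem~\ref{thm:main} determines the full isospectral set of each system in $\mathcal U$. If the areas are also assumed equal, the only remaining ambiguity on $\mathcal U$ is the sign of $b$ for a homogeneous system.

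Next, we show that the lengths of the orbits are needed, and not only the form $\omega$. Solve \eqref{eq:toda} starting from a normalized Anosov metric of non-constant curvature, with $b_1=0$. The solution is even in $t$. By Lemma~\ref{lem:toda}, the systems $(g(t),b(t))$ and $(g(t),-b(t))$ are related by a smooth orbit equivalence which preserves $\omega$ and is isotopic to the identity. They have the same area and opposite cohomology classes, which is the situation that the method of \cite{ADMT} does not reach. For small $t\neq0$, these systems lie in $\mathcal U$ and are neither homogeneous nor isometric. By Theorem~\ref{thm:main}, their marked length spectra differ.

\end{document}
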